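\documentclass{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\bl}{\operatorname{Bl}}
\newcommand{\homo}{\operatorname{Hom}}
\newcommand{\ia}{\mathfrak a}
\newcommand{\im}{\mathfrak m}
\newcommand{\iq}{\mathfrak q}
\newcommand{\cO}{\mathcal O}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Regular alterations over a henselian local ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove de Jong's alteration theorem for schemes of finite type over any complete Noetherian local ring and, more generally, over any quasi-excellent henselian local ring. The degree of the alteration is a power of the residue characteristic. For a general base of mixed characteristic, such a theorem was known only up to dimension three. The result also holds over $p$-adic Tate algebras. As an application, the Grothendieck group of every Noetherian local ring is finitely generated modulo numerical equivalence.
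\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{Motivation}

De Jong~\cite{dJ96} proved that every variety is the image of a regular scheme under a proper generically finite morphism, called a regular alteration. One expects the same for every integral quasi-excellent scheme, since this would follow from Grothendieck's conjecture on resolution of singularities. Over $\mathbb Q$, resolution itself is available~\cite{Tem08,Tem12}. In mixed characteristic, the published theorems on alterations restrict the dimension of the base. De Jong~\cite{dJ97} treated schemes of finite type over an excellent base of dimension at most two. Gabber showed how to make the degree prime to a given invertible prime~\cite[Exp.~X]{ILO}. Temkin~\cite{Tem17} removed all invertible primes from the degree and, using~\cite{CP}, allowed a base of dimension three. Thus the question was open already for schemes of finite type over $\mathbb Z_p[[x,y,z]]$.

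In arbitrary dimension, the substitute has been Gabber's local uniformization theorem~\cite[Exp.~VII and~IX]{ILO}. It covers a quasi-excellent scheme by finitely many regular ones, but the covering maps are not proper, even if the scheme is the spectrum of a complete local ring. This is enough for many questions in \'etale cohomology. It is not enough when one has to push coherent sheaves or cycles forward, as in intersection theory over local rings~\cite{Kur}. In this paper, we construct proper regular alterations over complete and henselian local rings of every dimension.

\subsubsection*{The method, results, and relation to~\cite{Tru} and~\cite{ILO}}

The main result is Theorem~\ref{theorem:main}. Let $A$ be a quasi-excellent henselian local ring of residue characteristic $p$, let $X$ be an integral separated scheme of finite type over $A$, and let $Z\subsetneq X$ be closed. The theorem provides a projective alteration $Y\to X$ of degree a power of $p$ such that $Y$ is regular and the preimage of $Z$ is a simple normal crossings divisor. It also applies when $A$ is topologically of finite type over a complete discrete valuation ring of mixed characteristic. The other results are the following.
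\begin{itemize}
\item Theorem~\ref{theorem:pairs} algebraizes a normal ring together with an arbitrary ideal coming from its Noether normalization, over a base of dimension one less. It refines Gabber's partial algebraization~\cite[Exp.~V, Th\'eor\`eme~3.1.3]{ILO}, which deals with a closed subset.
\item Corollary~\ref{cor:local} says that a normal quasi-excellent scheme has a projective regular alteration locally for the Nisnevich topology. It strengthens the local uniformization theorem in two respects: the map is proper, and its degree avoids all invertible primes at once.
\item Theorem~\ref{theorem:numerical} says that the Grothendieck group of any Noetherian local ring modulo numerical equivalence is a finitely generated free group. Kurano~\cite{Kur} proved this under hypotheses that guarantee regular alterations.
\end{itemize}
We do not know how to glue the local alterations. So the case of an arbitrary quasi-excellent scheme of mixed characteristic is not settled here.

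We share the theme of algebraizing pairs with Trushin~\cite{Tru}, who extended Elkik's algebraization theorem~\cite{Elk} to a scheme with a closed subscheme. For the purposes of desingularization, the two have to be algebraized as a pair, and one achieves this by replacing the given pair with another one of a special form. His theorem requires the subscheme to be rig-smooth, so we cannot apply it to the center of an arbitrary blow-up. We show that a similar strategy works for every center if the pair is algebraized in one variable only.

Much of the technique is due to Gabber. He combined Epp's theorem, a separable Noether normalization, Weierstrass preparation and Elkik's theorem to present a complete local ring as the completion of a relative curve~\cite[Exp.~IV and~V]{ILO}. To make this curve semistable, one has to alter its base. The altered base is no longer local, so the induction of~\cite[Exp.~VII]{ILO} is restarted at each of its points, and properness is lost. The new point is that an alteration of the base is dominated by a finite extension followed by the blow-up of a single ideal, and that this ideal can be algebraized along with the extension. Hence the induction can be run on all alterations of the base at once. Our control of the degree follows the idea of tame distillation from~\cite{Tem17}. The passage to henselian rings is a variant of the approximation argument of~\cite[Exp.~III]{ILO}.

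\subsubsection*{General plan of the proof of Theorem~\ref{theorem:main}}

By the relative theorems of~\cite{Tem17}, it suffices to turn an ideal $I$ of a normal local domain $R$ into a normal crossings divisor. An approximation argument allows us to assume that $R$ is complete. We then use induction on $\dim R$. The inductive step has two parts.

\paragraph{Step 1} We replace the pair $(R,I)$ by a special one. After an extension of $p$-power degree, $R$ is finite over $R_0=\Lambda[[x_1,\ldots,x_m]]$, where $\Lambda$ is a discrete valuation ring with uniformizer $\varpi$, and $R$ is tamely ramified along $\varpi=0$. By flattening, $I$ may be replaced by an ideal $J$ of $R_0$. This matters because $I$ may distinguish between the components of the special fiber, while $J$ is a power of $\varpi$ times an ideal that contains a Weierstrass polynomial.

\paragraph{Step 2} Such a pair $(R,JR)$ is the pullback, under a regular morphism, of a pair $(T,\ia)$ of finite type over $B_0=\Lambda[[x_1,\ldots,x_{m-1}]]$. The induction hypothesis applies to all alterations of $B_0$. Therefore, $(T,\ia)$ has a projective regular alteration, and we pull it back to $R$. The alteration of $T$ is obtained from an extension of the base followed by a modification, and this lets us control its degree after the pullback.

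\subsubsection*{Structure of the paper}

Section~1 contains notation. In Section~2, we recall the relative alteration theorems and reduce the problem to ideals. The tame Noether normalization is constructed in Section~3, and pairs are algebraized in Section~4. Section~5 explains how to transfer an alteration from a relative curve and from a completion. The main theorem and its applications are proved in Section~6.

\section{Conventions}

We fix a prime $p$. Rings are commutative and Noetherian, and schemes are Noetherian and separated. In Sections~2--5, all of them are defined over $\mathbb Z_{(p)}$. The field of fractions of a domain $R$ is denoted by $K(R)$, and similarly for integral schemes. We use the following facts without comment. The normalization of a quasi-excellent domain in a finite extension of its field of fractions is finite. The map from a quasi-excellent ring to its completion along any ideal is regular. Normality and regularity ascend along regular morphisms.

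An \emph{alteration} is a proper dominant generically finite morphism of integral schemes. It is a \emph{$p$-alteration} if its degree is a power of $p$, possibly $1$. A closed subset of a regular scheme is an \emph{snc divisor} if it is a union of effective Cartier divisors such that, at every point, the equations of those passing through the point form a part of a regular system of parameters. The empty set is allowed. The preimage of an snc divisor under a regular morphism is snc. If the support of a Cartier divisor lies in an snc divisor, then this support is snc.

Following~\cite{Tem17}, we call an integral scheme $S$ \emph{universally resolvable} if, for every alteration $X\to S$ and every closed $Z\subsetneq X$, there is a projective $p$-alteration $Y\to X$ such that $Y$ is regular and the preimage of $Z$ is an snc divisor. An alteration of such a scheme is again universally resolvable. We apply the same term to rings.

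A \emph{monomialization} of a nonzero ideal $I$ of a domain $R$ is a projective $p$-alteration $Y\to\spec R$ such that $Y$ is regular and $I\cO_Y$ is invertible with snc support. We say that $R$ has property~(M) if every nonzero ideal of $R$ has a monomialization. Fields and discrete valuation rings have property~(M). If a finite extension of $R$ of $p$-power degree has property~(M), then so does $R$.

A \emph{standard ring} in $m$ variables is a ring $R_0$ of one of the following types:
\begin{itemize}
\item[(a)] $k[[x_1,\ldots,x_m]]$, where $k$ is a field of characteristic $p$;
\item[(b)] $\Lambda[[x_1,\ldots,x_m]]$;
\item[(c)] $\Lambda\{x_1,\ldots,x_m\}$, the $\varpi$-adic completion of $\Lambda[x_1,\ldots,x_m]$.
\end{itemize}
Here $\Lambda$ is a complete discrete valuation ring of mixed characteristic $(0,p)$ with uniformizer $\varpi$ and residue field $k$. For type~(a), we put $\varpi=1$. Standard rings are regular and excellent (see~\cite{Val} for type~(c)). An element of $R_0$ is \emph{primitive} if its image in $k[[x_1,\ldots,x_m]]$ is nonzero. Every nonzero element is a power of $\varpi$ times a primitive one.

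An \emph{admissible extension} of $R_0$ is a normal domain $R\supseteq R_0$ that is finite and generically \'etale over $R_0$. For type~(b), we require in addition that $R$ be tamely ramified over the prime $(\varpi)$. This means that all ramification indices are prime to $p$ and all residue field extensions are separable.

\section{Alterations and ideals}

\subsection{The relative theorems}

The next theorem is contained in~\cite[Theorems~4.3.1 and~4.2.1]{Tem17}, applied to the set of primes $\{p\}$. It refines~\cite[Exp.~X, Theorems~3.5 and~3.4]{ILO}, which in turn go back to~\cite{dJ96,dJ97}.

\begin{theorem}\label{theorem:relative}
Let $S$ be an integral, quasi-excellent, universally resolvable scheme with generic point $\eta$. Let $X\to S$ be a dominant morphism of finite type with $X$ integral, and let $Z\subsetneq X$ be closed and reduced.
\begin{enumerate}
\item The scheme $X$ is universally resolvable.
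\item Suppose that $X_\eta$ is a smooth geometrically irreducible curve and that $Z_\eta$ is \'etale over $\eta$. Then there are a projective $p$-alteration $S'\to S$ and a projective modification $Y$ of the closure of $X_\eta\times_S S'$ in $X\times_S S'$ such that $Y$ is regular and the preimage of $Z$ in $Y$ lies in an snc divisor.
\end{enumerate}
\end{theorem}

\subsection{Reduction to ideals}

\begin{lemma}\label{lemma:to_ideals}
Let $A$ be a quasi-excellent domain. Suppose that every normal domain that is a finite extension of $A$ has property~(M). Then $A$ is universally resolvable.
\end{lemma}
\begin{proof}
Take an alteration $X\to\spec A$ and a closed $Z\subsetneq X$. Let $R$ be the normalization of $A$ in $K(X)$. Let $X_1$ be obtained by normalizing $X$ and then blowing up the preimage of $Z$. The morphism $X_1\to\spec R$ is proper and birational. By~\cite[5.7.12]{RG}, it is dominated by the blow-up of a nonzero ideal $I\subseteq R$. Choose a nonzero $g\in R$ that vanishes on the preimage of $Z$ in $X_1$.

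Let $Y$ be a monomialization of $gI$. Then $I\cO_Y$ is invertible, so $Y\to\spec R$ factors through $X_1$. The preimage of $Z$ in $Y$ is the support of a Cartier divisor and lies in $V(g)$. Hence it is snc. The morphism $Y\to X$ is projective because $Y$ is projective over $A$, and its degree equals that of $Y\to\spec R$.
\end{proof}

\begin{lemma}\label{lemma:from_below}
Let $R_0\subseteq R$ be a finite extension of domains and let $I\subseteq R$ be a nonzero ideal. There is a nonzero ideal $J\subseteq R_0$ such that every monomialization of $JR$ is a monomialization of $I$.
\end{lemma}
\begin{proof}
The morphism $\bl_I\spec R\to\spec R_0$ is proper and generically finite. By the flattening theorem~\cite[5.2.2]{RG}, there is a nonzero ideal $J_1\subseteq R_0$ such that the strict transform $X'$ of $\bl_I\spec R$ is flat over $S'=\bl_{J_1}\spec R_0$. Then $X'\to S'$ is finite. Take a nonzero $g\in I\cap R_0$ and put $J=gJ_1$.

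Let $Y$ be a monomialization of $JR$. Since $J_1\cO_Y$ is invertible, $Y$ maps to $S'$. The inclusion $K(X')=K(R)\subseteq K(Y)$ gives a section of the finite morphism $X'\times_{S'}Y\to Y$ over the generic point. This section extends to $Y$ because $Y$ is normal. We get a morphism $Y\to\bl_I\spec R$. It is a morphism over $R$, as can be checked at the generic point. Thus $I\cO_Y$ is invertible. Its support lies in $V(g)$ and is therefore snc.
\end{proof}

\section{Tame Noether normalization}

This section follows~\cite[Exp.~IV]{ILO}. There the special fiber is made generically reduced by an extension of uncontrolled degree. We only make its multiplicities prime to $p$, and this can be done by an extension of $p$-power degree.

\subsection{Multiplicities of the special fiber}

For a field $F$ of characteristic $p$, we write $F^{p^\infty}=\bigcap_j F^{p^j}$. It is the largest perfect subfield of $F$. We need Epp's theorem~\cite{Epp} in the form of~\cite[Tag~09F9]{Stacks}. Let $V\subseteq W$ be an extension of discrete valuation rings with residue fields $\kappa_V\subseteq\kappa_W$ of characteristic $p$, and suppose that $\kappa_W^{p^\infty}$ consists of elements separable algebraic over $\kappa_V$. The theorem says that, after a finite extension of $K(V)$ and normalization of both rings, all ramification indices are equal to $1$.

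\begin{lemma}\label{lemma:core}
Let $D$ be a complete local domain of characteristic $p$ with residue field $k$, and put $k_0=k^{p^\infty}$. Suppose that $k_0\to D$ is a lifting of the inclusion $k_0\subseteq k$. Then $K(D)^{p^\infty}$ is algebraic over $k_0$.
\end{lemma}
\begin{proof}
The normalization $D'$ of $D$ is local, and its residue field $k'$ is finite over $k$. A nonzero element of $K(D)^{p^\infty}$ has valuation zero at every height one prime of $D'$, so it is a unit of $D'$. Hence $K(D)^{p^\infty}$ embeds over $k_0$ into $k'^{p^\infty}$. Let $a\in k'^{p^\infty}$. If $a=b^{p^j}$ with $b\in k'$, then the coefficients of the characteristic polynomial of $a$ over $k$ are the $p^j$-th powers of those for $b$. This holds for every $j$, so the coefficients lie in $k_0$.
\end{proof}

The following lemma is a known consequence of the existence of complements to wild inertia; see~\cite{KPR} and~\cite{Tem17}.

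\begin{lemma}\label{lemma:complement}
Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$ with perfect residue field, and let $L/K$ be a finite Galois extension. There is a finite extension $K_1/K$ of $p$-power degree such that $LK_1/K_1$ is tamely ramified.
\end{lemma}
\begin{proof}
Let $G$ be the absolute Galois group of $K$, let $P$ be its wild inertia subgroup, and let $N$ be the subgroup fixing $L$. The group $G/P$ is an extension of the Galois group of a field of characteristic $p$ by a group of order prime to $p$. Hence its $p$-cohomological dimension is at most one, and the pro-$p$ group $P$ has a closed complement $H$ in $G$~\cite[I, \S3.4]{Ser}. The compact set $P\setminus N$ does not meet $H$. Therefore, it does not meet some open subgroup $U\supseteq H$. Since $UP=G$, the index of $U$ is a power of $p$. Let $K_1$ be the fixed field of $U$. Its wild inertia group is $U\cap P\subseteq N$.
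\end{proof}

\begin{lemma}\label{lemma:multiplicities}
Let $R$ be a complete normal local domain of mixed characteristic $(0,p)$. There are a normal finite extension $R_1$ of $R$ of $p$-power degree and a complete discrete valuation ring $V_1\subseteq R_1$, dominated by $R_1$ and with perfect residue field, such that the uniformizer of $V_1$ has valuation prime to $p$ at every height one prime of $R_1$ containing $p$.
\end{lemma}
\begin{proof}
Let $k$ be the residue field of $R$ and put $k_0=k^{p^\infty}$. The ring of Witt vectors $W(k_0)$ embeds canonically into $R$. Let $V$ be its integral closure in $K(R)$; it lies in $R$. Consider a finite subextension of $V/W(k_0)$. Its residue field is a perfect subfield of $k$, hence equals $k_0$. Its ramification index is at most the valuation of $p$ at any height one prime of $R$ containing $p$. So the degrees of these subextensions are bounded, and $V$ is finite over $W(k_0)$. The field $K=K(V)$ is algebraically closed in $K(R)$. Thus $K(R)\otimes_K K'$ is a field for every finite extension $K'/K$. We denote by $V_{K'}$ the normalization of $V$ in $K'$, and by $R_{K'}$ the normalization of $R$ in this field.

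Call $K'$ \emph{good} if every height one prime of $R_{K'}$ containing $p$ has ramification index $1$ over $V_{K'}$. A finite extension of $V_{K'}$ is an \'etale extension followed by the adjunction of a root of an Eisenstein polynomial. Both operations preserve ramification index $1$, because an Eisenstein polynomial stays Eisenstein in an extension of index $1$. By Lemma~\ref{lemma:core}, Epp's theorem applies to $V\subseteq R_\iq$ for each of the finitely many height one primes $\iq\ni p$. It follows that there is a finite Galois extension $L/K$ all of whose finite extensions are good.

Choose $K_1$ by Lemma~\ref{lemma:complement}, and put $R_1=R_{K_1}$ and $V_1=V_{K_1}$. Let $\iq\ni p$ be a height one prime of $R_1$ and let $\iq'$ be a prime of $R_{LK_1}$ above it. Since $LK_1$ is good, the ramification index of $\iq'$ over $V_1$ equals that of $LK_1/K_1$, which is prime to $p$. The ramification index of $\iq$ over $V_1$ divides it.
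\end{proof}

\subsection{The normalization}

We use the Cohen--Gabber theorem~\cite[Exp.~IV, Th\'eor\`eme~2.1.1]{ILO}. It says that a complete, reduced, equidimensional local ring of characteristic $p$ is finite, torsion free and generically \'etale over a subring $k[[t_1,\ldots,t_d]]$, where $k$ is a coefficient field.

\begin{proposition}\label{prop:normalization}
Let $R$ be a complete normal local domain of residue characteristic $p$ and dimension $n\geqslant 2$. Then $R$ has a finite extension of $p$-power degree that is an admissible extension of a standard ring of type~(a) or~(b).
\end{proposition}
\begin{proof}
In characteristic $p$, this is the Cohen--Gabber theorem. In mixed characteristic, take $R_1$ and $V_1$ from Lemma~\ref{lemma:multiplicities}. Let $\varpi$ be a uniformizer of $V_1$, let $k_1$ be its residue field, and let $k$ be the residue field of $R_1$. The ring $\bar R=R_1/\sqrt{\varpi R_1}$ is reduced and equidimensional of dimension $n-1$. Choose a subring $k[[t_1,\ldots,t_{n-1}]]\subseteq\bar R$ by the Cohen--Gabber theorem. A perfect subfield of $k$ has only one lifting to $\bar R$. Hence the coefficient field $k\to\bar R$ extends the map $k_1\to\bar R$ induced by $V_1\subseteq R_1$.

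Let $\Lambda\supseteq V_1$ be a complete discrete valuation ring with uniformizer $\varpi$ and residue field $k$~\cite[Theorem~29.1]{Mat}. The extension $k/k_1$ is separable, so $\Lambda$ is formally smooth over $V_1$ for the $\varpi$-adic topology~\cite[Theorem~28.10]{Mat}. Thus $\Lambda\to k\to\bar R$ lifts to a $V_1$-homomorphism $\Lambda\to R_1$. Lifting the elements $t_i$, we obtain a homomorphism
$$
R_0=\Lambda[[x_1,\ldots,x_{n-1}]]\to R_1 .
$$
It is finite because $R_1/(\varpi,x_1,\ldots,x_{n-1})$ is Artinian with residue field $k$. It is injective because the dimensions agree, and it is generically \'etale because the characteristic is zero. The primes above $(\varpi)$ are the height one primes of $R_1$ containing $p$. Their ramification indices are prime to $p$ by Lemma~\ref{lemma:multiplicities}. Their residue fields are the function fields of the components of $\spec\bar R$, so they are separable over $K(k[[t_1,\ldots,t_{n-1}]])$.
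\end{proof}

\section{Algebraization of pairs}

For a ring $T_0$ and a nonzerodivisor $t\in T_0$, we denote by $T_0^h$ the henselization of $T_0$ along $(t)$. It is the filtered colimit of the \'etale $T_0$-algebras $T_1$ with $T_1/tT_1=T_0/tT_0$. The following is Elkik's theorem on \'etale covers~\cite{Elk}; see~\cite[Proposition~5.4.53]{GR}.

\begin{theorem}\label{theorem:elkik}
Let $H$ be a ring that is henselian along a nonzerodivisor $t$, and let $\widehat H$ be its $t$-adic completion. Base change is an equivalence between finite \'etale $H[1/t]$-algebras and finite \'etale $\widehat H[1/t]$-algebras.
\end{theorem}

\subsection{Special pairs}

\begin{proposition}\label{prop:special}
Let $T_0$ be an excellent normal domain and let $s,t\in T_0$ be nonzero. Suppose that the $t$-adic completion $R_0$ of $T_0$ is a domain. Let $R$ be a normal domain that is a finite extension of $R_0$, and let $J'\subseteq R_0$ be an ideal. Assume that
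\begin{enumerate}
\item $R[1/s]\cong E\otimes_{T_0^h}R_0$ as $R_0$-algebras, where $E$ is finite \'etale over $T_0^h[1/s]$;
\item $t\in J'$.
\end{enumerate}
Then there are a normal domain $T\supseteq T_0$ of finite type over $T_0$, an ideal $\ia'\subseteq T$, and a regular $T_0$-homomorphism $T\to R$ such that $K(T)$ is finite over $K(T_0)$ and $\ia'R=J'R$.
\end{proposition}
\begin{proof}
The algebra $E$ descends to a finite \'etale $T_1[1/s]$-algebra $E_1$ for some $T_1$ as above. The ring $T_1$ is normal and excellent, and $R_0$ is its $t$-adic completion. So $T_1\to R_0$ is regular. Let $\widetilde T$ be the normalization of $T_1$ in $E_1$. Then $\widetilde T\otimes_{T_1}R_0$ is normal and finite over $R_0$. The element $s$ is a nonzerodivisor in it, and inverting $s$ gives $R[1/s]$. Therefore, this ring is the integral closure of $R_0$ in $R[1/s]$, that is,
$$
\widetilde T\otimes_{T_1}R_0=R .
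$$
In particular, $\widetilde T\to R$ is regular. The ring $\widetilde T$ is a product of normal domains. Let $T$ be the factor through which the map to $R$ passes.

Since $T_0/tT_0=R_0/tR_0$ and $t\in J'$, the ideal $J'$ is generated by its preimage in $T_0$. We let $\ia'$ be the ideal of $T$ generated by this preimage.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{theorem:pairs}
Let $R_0$ be a standard ring in $m\geqslant 1$ variables, let $R$ be an admissible extension of $R_0$, and let $J\subseteq R_0$ be a nonzero ideal. Then there exist a subring $B_0\subseteq R_0$, which is a standard ring of the same type in $m-1$ variables, a normal domain $T\supseteq B_0$ of finite type over $B_0$, a nonzero ideal $\ia\subseteq T$, and a regular $B_0$-homomorphism $T\to R$ such that
\begin{enumerate}
\item $\ia R=JR$;
\item $K(T)$ has transcendence degree one over $K(B_0)$;
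\item the separable closure of $K(B_0)$ in $K(R)$ is finite over $K(B_0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Write $J=\varpi^aJ'$, where $J'$ contains a primitive element $f_1$. Since $R$ is generically \'etale over $R_0$, there is a primitive $f_2$ such that $R[1/\varpi f_2]$ is \'etale over $R_0$. Put $f=x_1f_1f_2$. This is a primitive non-unit.

We apply Weierstrass preparation; see~\cite[VII, \S3]{Bour} for types~(a) and~(b), and~\cite[\S5.2]{BGR} for type~(c). After a change of coordinates $x_i\mapsto x_i+x_m^{e_i}$ for $i<m$, we have $f=uF$, where $u\in R_0^\times$ and $F\in B_0[x_m]$ is monic of positive degree. Here $B_0$ is the standard ring in $x_1,\ldots,x_{m-1}$. Moreover, for $T_0=B_0[x_m]$ and all $N$, Weierstrass division gives
\begin{equation}\label{eq:division}
T_0/F^NT_0=R_0/F^NR_0 .
\end{equation}
Thus $F\in J'$, and $R[1/s]$ is \'etale over $R_0$ for $s=\varpi F$. We now choose $t$ so that the hypotheses of Proposition~\ref{prop:special} hold.

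Type~(a). We take $t=s=F$. The ring $R_0$ is $F$-adically complete, so it is the $F$-adic completion of $T_0$ by~\eqref{eq:division}. Condition~1 follows from Theorem~\ref{theorem:elkik}.

Type~(c). We take $t=s=\varpi F$. For $Q=T_0$ and $Q=R_0$, there are exact sequences
$$
0\to Q/\varpi^NQ\stackrel{F^N}{\longrightarrow}Q/t^NQ\to Q/F^NQ\to 0 .
$$
Their outer terms agree, so $T_0/t^NT_0=R_0/t^NR_0$. The ring $R_0$ is $\varpi$-adically complete, hence $t$-adically complete. So it is the $t$-adic completion of $T_0$, and Theorem~\ref{theorem:elkik} again gives condition~1.

Type~(b). We take $t=F$. As for type~(a), $R_0$ is the $F$-adic completion of $T_0$. It remains to deal with the ramification along $\varpi$. Let $e$ be a common multiple, prime to $p$, of the ramification indices of $R$ over $(\varpi)$. Let $\Lambda'$ be the ring of integers of the splitting field of $z^e-\varpi$ over $K(\Lambda)$, and let $\Gamma$ be the Galois group of this field. Put $R_0'=R_0\otimes_\Lambda\Lambda'=\Lambda'[[x_1,\ldots,x_m]]$, and let $R'$ be the normalization of $R\otimes_\Lambda\Lambda'$. By Abhyankar's lemma~\cite[Tag~0BRM]{Stacks}, $R'$ is \'etale over the height one prime of $R_0'$ that contains $\varpi$. It is also \'etale away from $V(s)$. By purity of the branch locus~\cite[Tag~0BMB]{Stacks}, $R'[1/F]$ is \'etale over $R_0'[1/F]$.

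The ring $H=T_0^h\otimes_\Lambda\Lambda'$ is henselian along $F$, and its completion is $R_0'$. By Theorem~\ref{theorem:elkik}, $R'[1/F]$ comes from a finite \'etale $H[1/F]$-algebra $E'$. Since the theorem is an equivalence of categories, the semilinear action of $\Gamma$ on $R'[1/F]$ comes from one on $E'$. The extension $T_0^h[1/s]\to H[1/s]$ is Galois with group $\Gamma$. Hence $E=(E'[1/s])^\Gamma$ is finite \'etale over $T_0^h[1/s]$, and its base change to $R_0$ is $(R'[1/s])^\Gamma=R[1/s]$. This is condition~1.

In all three cases, $t\in J'$. Proposition~\ref{prop:special} gives $T$ and $\ia'$, and we put $\ia=\varpi^a\ia'$. Then items~1 and~2 hold. Finally, $R_0\subseteq K(B_0)((x_m))$, so $K(B_0)$ is algebraically closed in $K(R_0)$. Therefore, any finite separable extension of $K(B_0)$ inside $K(R)$ is linearly disjoint from $K(R_0)$. Its degree is at most $[K(R):K(R_0)]$, which proves item~3.
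\end{proof}

\section{Transfer of alterations}

\subsection{From a relative curve}

The pullback of a $p$-alteration under a regular morphism may split into components whose degrees are not powers of $p$. To prevent this, we first enlarge the base of the curve.

\begin{proposition}\label{prop:curve}
Let $B_0$ be an excellent universally resolvable domain. Let $T\supseteq B_0$ be a normal domain of finite type over $B_0$ such that $K(T)$ has transcendence degree one over $K(B_0)$. Let $T\to R$ be a regular homomorphism to a normal domain, and suppose that the separable closure $K$ of $K(B_0)$ in $K(R)$ is finite over $K(B_0)$. Then $\ia R$ has a monomialization for every nonzero ideal $\ia\subseteq T$.
\end{proposition}
\begin{proof}
Let $T'$ be the normalization of $T$ in the compositum $K(T)K\subseteq K(R)$. Then $T'\subseteq R$. The ring $T'\otimes_TR$ is regular over $T'$, hence normal. It is finite over $R$ and has a retraction onto $R$. So $R$ is one of its direct factors, and $T'\to R$ is regular. Replacing $T$ by $T'$, we may assume that $T$ contains the normalization $B$ of $B_0$ in $K$. The field $K$ is separably closed in $K(T)$, so the generic fiber of $T$ over $B$ is a geometrically irreducible curve.

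There is a finite purely inseparable extension $K_2/K$ with the following property: the normalization $C$ of $\spec(T\otimes_BK_2)_{\mathrm{red}}$ is smooth over $K_2$, and the reduced preimage of $V(\ia)$ in $C$ is \'etale over $K_2$. Indeed, both conditions hold over the perfect closure of $K$ and descend to a finite subextension. In characteristic zero, $K_2=K$. Let $B_2$ be the normalization of $B$ in $K_2$, and let $T_2$ be the normalization of $T$ in $K(C)$. Let $X$ be the blow-up of $\spec T_2$ along $\ia T_2$. The generic fiber of $X$ over $B_2$ is $C$, and $B_2$ is universally resolvable, being a finite extension of $B_0$.

Apply part~2 of Theorem~\ref{theorem:relative} to $X\to\spec B_2$ and the preimage of $V(\ia)$. We obtain a regular integral scheme $Y_0$ and a projective alteration $Y_0\to\spec T$ such that $\ia\cO_{Y_0}$ is invertible with snc support. Moreover, $K(Y_0)$ is generated by $K(T)$ and a finite extension $K'/K$ of $p$-power degree.

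Put $Y=Y_0\times_{\spec T}\spec R$. The morphism $Y\to Y_0$ is regular. Hence $Y$ is regular and $\ia\cO_Y$ is invertible with snc support. Clearly, $Y$ is projective over $R$. It remains to see that $Y$ is a $p$-alteration of $\spec R$. The scheme $Y_0$ is finite and flat over a dense open subset of $\spec T$. The preimage of this subset is dense in $Y$, since $Y\to Y_0$ is flat. Thus every component of $Y$ dominates $\spec R$. The generic fiber of $Y$ is the spectrum of $K(Y_0)\otimes_{K(T)}K(R)$, which is a nonzero reduced quotient of $K'\otimes_KK(R)$. Let $K'_s$ be the separable closure of $K$ in $K'$. Since $K$ is separably closed in $K(R)$, the ring $K'_s\otimes_KK(R)$ is a field. Its degree over $K(R)$ is $[K'_s:K]$, a power of $p$. Consequently, $K'\otimes_KK(R)$ is a local Artinian ring whose residue field has $p$-power degree over $K(R)$. So $Y$ is integral and its degree is a power of $p$.
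\end{proof}

\subsection{From the completion}

\begin{proposition}\label{prop:henselian}
Let $(R,\im)$ be a quasi-excellent henselian normal local domain. If $\widehat R$ has property~(M), then so does $R$.
\end{proposition}
\begin{proof}
The ring $\widehat R$ is a normal domain. In particular, $R$ is universally catenary~\cite[Theorem~31.6]{Mat}. Put $n=\dim R$. Let $I\subseteq R$ be a nonzero ideal and let $Y'$ be a monomialization of $I\widehat R$, of degree $\delta$. Write
\begin{equation}\label{eq:monomial}
I\cO_{Y'}=\prod_j\mathcal I_j^{a_j},\qquad a_j\geqslant 1,
\end{equation}
where the $\mathcal I_j$ are the invertible ideals of the components of the snc divisor.

By Popescu's theorem~\cite[Tag~07GC]{Stacks}, $\widehat R$ is a filtered colimit of smooth $R$-algebras. Hence there are a smooth $R$-algebra $C$, an $R$-homomorphism $\iota\colon C\to\widehat R$, and a projective $C$-scheme $\mathcal Y$ with $\mathcal Y\otimes_{C,\iota}\widehat R=Y'$. We may assume that the $\mathcal I_j$ come from locally principal ideals of $\mathcal Y$ that satisfy~\eqref{eq:monomial}. We may also assume that $\mathcal Y[1/g]$ is finite locally free of rank $\delta$ over $C[1/g]$ for some $g\in C$ with $\iota(g)\neq0$. Passing to a connected component, we make $C$ a domain. Let $r$ be its relative dimension over $R$.

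Replace $\mathcal Y$ by the schematic closure of $\mathcal Y[1/g]$. This does not change its base change to $\widehat R$, because the new base change is a closed subscheme of the integral scheme $Y'$ containing $Y'[1/\iota(g)]$. Now every irreducible component of $\mathcal Y$ is generically finite and dominant over $\spec C$.

Choose $N\geqslant2$ with $\iota(g)\notin\im^N\widehat R$. Since $C$ is smooth and $R$ is henselian, there is an $R$-homomorphism $\sigma\colon C\to R$ congruent to $\iota$ modulo $\im^N$. Put $Y=\mathcal Y\otimes_{C,\sigma}R$. It is projective over $R$, and
\begin{equation}\label{eq:congruence}
Y\otimes_RR/\im^N=Y'\otimes_{\widehat R}\widehat R/\im^N\widehat R .
\end{equation}
We claim that $Y$ is a monomialization of $I$.

Let $y$ be a closed point of $Y$. It lies in the closed fiber, so it is also a closed point of $Y'$. Let $\mathfrak n=\sigma^{-1}(\im)$. We have $\dim C_{\mathfrak n}=n+r$, and the dimension formula~\cite[Tag~02JU]{Stacks} gives
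$$
\dim\cO_{\mathcal Y,y}=n+r,\qquad \dim\cO_{Y',y}=n .
$$
The kernel of $\sigma$ is generated by $r$ elements in $C_{\mathfrak n}$. Hence $\dim\cO_{Y,y}\geqslant n$. On the other hand, \eqref{eq:congruence} identifies the cotangent spaces of $Y$ and $Y'$ at $y$, and the latter has dimension $n$. Thus $\cO_{Y,y}$ is regular. Under the same identification, the local generators of the ideals $\mathcal I_j$ that vanish at $y$ have the same classes for $Y$ and for $Y'$. So they form a part of a regular system of parameters of $\cO_{Y,y}$. This holds at all closed points. Therefore, $Y$ is regular, and~\eqref{eq:monomial} shows that $I\cO_Y$ is invertible with snc support.

The scheme $Y'$ is connected and proper over a complete local ring, so its closed fiber is connected. Every connected component of $Y$ meets this fiber. Hence $Y$ is connected and, being regular, integral. Finally, $\sigma(g)\neq0$ by the choice of $N$, and $Y$ is finite locally free of rank $\delta$ over $R[1/\sigma(g)]$. So $Y\to\spec R$ is an alteration of degree $\delta$.
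\end{proof}

\section{Existence of regular alterations}

\subsection{The main theorem}

\begin{proposition}\label{prop:induction}
The following rings are universally resolvable:
\begin{enumerate}
\item complete local domains of residue characteristic $p$;
\item standard rings of type~(c).
\end{enumerate}
\end{proposition}
\begin{proof}
1) We use induction on the dimension $n$. A domain that is a finite extension of a complete local domain is again complete and local. By Lemma~\ref{lemma:to_ideals}, it is enough to show that a complete normal local domain $R$ of dimension $n$ has property~(M). This is clear for $n\leqslant1$. For $n\geqslant2$, Proposition~\ref{prop:normalization} allows us to assume that $R$ is an admissible extension of a standard ring $R_0$ of type~(a) or~(b). By Lemma~\ref{lemma:from_below}, it suffices to monomialize $JR$ for a nonzero ideal $J\subseteq R_0$. Apply Theorem~\ref{theorem:pairs}. The resulting ring $B_0$ is a complete local domain of dimension $n-1$, so it is universally resolvable. Proposition~\ref{prop:curve} now gives a monomialization of $\ia R=JR$.

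2) We use induction on the number $m$ of variables. Let $R$ be a normal domain that is a finite extension of $R_0=\Lambda\{x_1,\ldots,x_m\}$. If $m=0$, then $R$ is a discrete valuation ring. In general, $R$ is an admissible extension, since $K(R_0)$ has characteristic zero. As above, Lemma~\ref{lemma:from_below}, Theorem~\ref{theorem:pairs} and Proposition~\ref{prop:curve} show that $R$ has property~(M). We conclude by Lemma~\ref{lemma:to_ideals}.
\end{proof}

\begin{theorem}\label{theorem:main}
Let $A$ be one of the following rings:
\begin{enumerate}
\item a quasi-excellent henselian local ring of residue characteristic $p$, for instance, a complete one;
\item a quotient of $\Lambda\{x_1,\ldots,x_m\}$, where $\Lambda$ is a complete discrete valuation ring of mixed characteristic $(0,p)$.
\end{enumerate}
Let $X$ be an integral separated scheme of finite type over $A$, and let $Z\subsetneq X$ be a closed subset. Then there exists a projective alteration $f\colon Y\to X$ of degree a power of $p$ such that $Y$ is regular and $f^{-1}(Z)$ is an snc divisor.
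\end{theorem}
\begin{proof}
Passing to a quotient of $A$, we may assume that $A$ is a domain and that $X$ dominates $\spec A$. By part~1 of Theorem~\ref{theorem:relative}, it is enough to show that $A$ is universally resolvable.

In the first case, let $R$ be a normal domain that is a finite extension of $A$. It is a quasi-excellent henselian local ring. Its completion is universally resolvable by Proposition~\ref{prop:induction}. Applying this to the blow-up of an ideal and its exceptional divisor, we see that $\widehat R$ has property~(M). By Proposition~\ref{prop:henselian}, so does $R$, and Lemma~\ref{lemma:to_ideals} applies.

In the second case, suppose first that $\varpi=0$ in $A$. Then $A$ is of finite type over the residue field $k$ of $\Lambda$, and we apply Theorem~\ref{theorem:relative} with $S=\spec k$. Otherwise, $A$ is flat over $\Lambda$. A Noether normalization $k[y_1,\ldots,y_d]\subseteq A/\varpi A$ lifts to a finite homomorphism $\Lambda\{y_1,\ldots,y_d\}\to A$. It is injective because $\varpi$ is a nonzerodivisor in $A$ and the map is injective modulo $\varpi$. So $\spec A$ is an alteration of the spectrum of a standard ring of type~(c), and Proposition~\ref{prop:induction} applies.
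\end{proof}

In the second case, no smoothness of the generic fiber is assumed, and the alteration covers the whole affine formal scheme.

\begin{corollary}\label{cor:local}
Let $X$ be a normal integral quasi-excellent scheme, let $Z\subsetneq X$ be closed, and let $x\in X$ be a point of residue characteristic $p$. There exist a connected \'etale neighborhood $(U,u)$ of $x$ with $k(u)=k(x)$ and a projective $p$-alteration $Y\to U$ such that $Y$ is regular and the preimage of $Z$ is an snc divisor.
\end{corollary}
\begin{proof}
The henselization $A$ of $\cO_{X,x}$ is a quasi-excellent normal domain~\cite[Exp.~I]{ILO}. Apply Theorem~\ref{theorem:main} to $\spec A$ and the preimage of $Z$. The resulting alteration and the components of its snc divisor descend to a projective scheme $Y$ over some connected neighborhood $(U,u)$ with $k(u)=k(x)$. The morphism $\spec A\to U$ is a limit of \'etale morphisms. Hence $Y$ is regular, and the preimage of $Z$ is snc, at every point above $u$. By quasi-excellence, the locus where these conditions fail is closed in $Y$. We remove its image from $U$. The generic fiber of $Y$ becomes the spectrum of a field of $p$-power degree after extension of scalars to $K(A)$, so it is already such a spectrum over $K(U)$. It remains to take the component of $Y$ that dominates $U$.
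\end{proof}

At points of residue characteristic zero, the same statement holds with a birational morphism by~\cite{Tem12}.

\subsection{Numerical equivalence}

Let $A$ be a Noetherian local ring, and let $G_0(A)$ be the Grothendieck group of finite $A$-modules. A bounded complex $F$ of finite free $A$-modules with homology of finite length defines a homomorphism
$$
\chi_F\colon G_0(A)\to\mathbb Z,\qquad [M]\mapsto\sum_i(-1)^i\operatorname{length}H_i(F\otimes_AM).
$$
Following~\cite{Kur}, we denote by $\overline{G_0}(A)$ the quotient of $G_0(A)$ by the intersection of the kernels of all $\chi_F$. The strategy of the next proof is Kurano's. Theorem~\ref{theorem:main} supplies the alterations that it needs.

\begin{theorem}\label{theorem:numerical}
For every Noetherian local ring $A$, the group $\overline{G_0}(A)$ is finitely generated and free.
\end{theorem}
\begin{proof}
It is enough to show that the forms $\chi_F$ span a finite-dimensional $\mathbb Q$-vector space. Indeed, finitely many of them then embed $\overline{G_0}(A)$ into a free group of finite rank. Since $\chi_F(M)=\chi_{F\otimes\widehat A}(\widehat M)$, we may assume that $A$ is complete. Every integral closed subscheme of $\spec A$ then has a projective regular alteration. This follows from Theorem~\ref{theorem:main} if the residue characteristic is positive, and from~\cite{Tem12} if it is zero.

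First, we show that, for every closed subscheme $W\subseteq\spec A$, the space $G_0(W)_{\mathbb Q}$ is spanned by direct images from finitely many regular projective $W$-schemes. We use Noetherian induction and may assume that $W$ is reduced and nonempty. Let $\pi\colon Y\to W$ be a projective regular alteration of an irreducible component of $W$, of degree $\delta$. Choose a nonempty open subset $W^\circ\subseteq W$ inside this component over which $\pi$ is finite and $\pi_*\cO_Y$ is free. Given $\alpha\in G_0(W)$, extend $\pi^*(\alpha|_{W^\circ})$ to a class $\beta\in G_0(Y)$. Then $\delta\alpha-\pi_*\beta$ vanishes on $W^\circ$. So it comes from $W\setminus W^\circ$, to which the induction hypothesis applies.

It remains to show that, for one regular projective $\pi\colon Y\to\spec A$, the forms $\chi_F\circ\pi_*$ span a finite-dimensional space. The group $G_0(Y)$ is generated by vector bundles. Let $Y_0$ be the closed fiber of $Y$. The homology sheaves of $\pi^*F$ are supported on $Y_0$, so their alternating sum defines a class $\gamma_F\in G_0(Y_0)$ by d\'evissage. For a vector bundle $E$ on $Y$, the projection formula gives
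$$
\chi_F(\pi_*[E])=\chi\bigl(Y_0,\gamma_F\cdot[E|_{Y_0}]\bigr).
$$
Thus all our forms come from the image of the map $G_0(Y_0)\to\homo(K^0(Y_0),\mathbb Z)$ defined by the Euler characteristic. The scheme $Y_0$ is projective over a field. This image has finite rank by the Riemann--Roch theorem and the finite generation of cycles modulo numerical equivalence~\cite[Theorem~18.3 and Example~19.1.4]{Ful}.
\end{proof}

\end{document}
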